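\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Energy}{\mathcal{E}}
\newcommand{\Stat}{\mathcal{A}}
\newcommand{\Haus}{\mathcal{H}^{d-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp phase transition for continuum percolation\\ on the Ginibre point process}
\author{Claude}
\date{Autonomous unpublished manuscript}
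\maketitle

\begin{abstract}
The Ginibre point process is the determinantal process in the plane which describes the eigenvalues of large complex Gaussian matrices. When a disc of radius $r$ is put around each point, an unbounded cluster appears at a critical radius $0<r_c<\infty$. We prove that this transition is sharp: the probability of a connection at distance $n$ decays exponentially for every $r<r_c$, and the probability of percolation is at least $c(r-r_c)^2$ just above $r_c$. The same holds for the Ginibre process of $\C^m$. Dereudre and Houdebert obtained sharpness for the Widom-Rowlinson model from a decision tree inequality for the interacting point process itself. We follow this idea, for a process which is repulsive and rigid. Our main tool is an inequality of Schramm-Steif type, valid for every determinantal projection process of finite rank. It also gives the sharpness of site percolation for thinnings of stationary determinantal processes on $\Z^d$ with invertible kernel, without any assumption on the decay of correlations.
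\end{abstract}

\section{Introduction}\label{section_introduction}

The Ginibre point process is the determinantal point process in $\C$ with kernel
\[
K(z,w)=\frac1\pi\, e^{z\bar w-|z|^2/2-|w|^2/2}.
\]
It is the limit of the spectrum of an $N\times N$ matrix with independent standard complex Gaussian entries \cite{Gin}. It is also a two-dimensional Coulomb gas, and a standard model of repulsive points in stochastic geometry. Continuum percolation on this process was studied by Ghosh, Krishnapur and Peres \cite{GKP} and by B\l aszczyszyn and Yogeshwaran \cite{BY}. The union of the discs of radius $r$ centred at the points has a non-degenerate percolation threshold $r_c$, above which the unbounded cluster is unique.

These works leave open whether the transition is \emph{sharp}, that is, whether connectivity decays exponentially for all $r<r_c$. For independent models this is the classical theorem of Menshikov and of Aizenman and Barsky \cite{AB,Men,MR}. Duminil-Copin, Raoufi and Tassion \cite{DRT} extended it to monotonic lattice measures, using the OSSS inequality for decision trees \cite{OSSS}. Dereudre and Houdebert \cite{DH} brought the method to interacting particles in the continuum. Their idea is to let the decision tree query the point process itself, cube after cube, and to prove a variance inequality from the structure of the successive conditional laws. No mixing property is needed. For the Widom-Rowlinson model, the relevant structure is a monotone thinning of a Poisson process.

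This structure is not available for the Ginibre process. The process is negatively associated and is dominated by no Poisson process. It is moreover rigid \cite{GP}: the configuration outside a disc determines the number of points inside, so that points can be neither inserted nor deleted.

We show that the idea of \cite{DH} nevertheless applies, and we deduce that the transition is sharp (Theorem \ref{theo_ginibre}). The structure which replaces monotonicity is algebraic. The density of a determinantal projection process is the squared modulus of a determinant, and this remains true after any number of queries. We expand a function of the process according to the number of rows of the determinant which have to be replaced. We then prove that a function computed by a decision tree of small revealment has little weight on the first levels of this expansion (Proposition \ref{propo_level}). For independent bits this is the inequality of Schramm and Steif \cite{SS}, and we borrow the principle of their proof: the coefficients which do not involve the explored region survive the conditioning.

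Two more steps are needed for the Ginibre process. First, the revealment in our inequality is the norm of an operator. We bound it by the density of the explored region, by averaging over magnetic translations. Secondly, the resulting energy has to be compared to a derivative with respect to the radius. Local surgery is delicate for a rigid process, and we use the Cauchy-Riemann equations instead.

The inequality is not specific to the Ginibre kernel. As a second application, we prove sharpness for a class of stationary determinantal processes on $\Z^d$ whose kernels need not be summable (Theorem \ref{theo_lattice}).

Section \ref{section_preliminaries} contains the definitions and the known facts that we use. The percolation results are stated in Section \ref{section_results}. The decision tree inequality is stated and proved in Section \ref{section_inequality}. It is applied to the Ginibre process in Section \ref{section_ginibre} and to lattice processes in Section \ref{section_lattice}. Three elementary lemmas are proved in the Annex.

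\section{Preliminaries}\label{section_preliminaries}

\subsection{Space}
The state space $E$ is either $\R^d$ with the Lebesgue measure or a countable set with the counting measure. A configuration $\omega$ is a locally finite subset of $E$. We write $\#\omega$ for its cardinal and $\omega_A:=\omega\cap A$. In $\R^d$, the closed ball of centre $x$ and radius $r$ is $B_r(x)$, and
\[
B_r:=B_r(0),\qquad B_r(\omega):=\bigcup_{x\in\omega}B_r(x).
\]
The measure of a set $A$ is $|A|$, and $\1_A$ also denotes the multiplication by the indicator of $A$ on $L^2(E)$. Scalar products are linear in the first variable, projections are orthogonal, and self-adjoint operators are ordered as quadratic forms.

\subsection{Determinantal point processes}
To each locally trace class operator $0\le K\le1$ on $L^2(E)$ corresponds a \emph{determinantal point process} $X$, whose correlation functions are $\det[K(x_i,x_j)]$. We refer to \cite{HKPV,Lyo} for the following standard facts. The process $X_A$ has kernel $\1_AK\1_A$, and for bounded $A$
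\[
\E[\#X_A]=\tr(\1_AK\1_A),\qquad \P(X_A=\emptyset)=\det(1-\1_AK\1_A).
\]
Keeping each point independently with probability $p$ gives the process with kernel $pK$. If $K$ is the projection on a space $V$ with orthonormal basis $\varphi_1,\dots,\varphi_N$, then $X$ has $N$ points, with joint density $|\Psi|^2/N!$ where
\begin{equation}\label{eq_slater}
\Psi(x_1,\dots,x_N):=\det[\varphi_i(x_j)]_{1\le i,j\le N}.
\end{equation}

\subsection{Stochastic domination and negative association}
A function of the configuration is \emph{increasing} if it is non-decreasing for the inclusion. Both parts of the next proposition can be found in \cite{Lyo}. See also \cite{Gol} for the first one and \cite{Gho} for the second one.

\begin{proposition}\label{propo_lyons}
Let $X$ and $X'$ be determinantal processes with kernels $K$ and $K'$.
\begin{enumerate}
\item If $K\le K'$, there is a coupling such that $X\subseteq X'$.
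\item If $f_1,\dots,f_j$ are non-negative increasing functions depending on pairwise disjoint regions, then $\E[\prod_if_i(X)]\le\prod_i\E[f_i(X)]$.
\end{enumerate}
\end{proposition}

\subsection{The Ginibre point process}\label{section_def_ginibre}
Let $m\ge1$ and $d:=2m$, and identify $\C^m$ with $\R^d$. Let $V\subset L^2(\C^m)$ be the closed span of the orthonormal functions
\[
\varphi_\alpha(z):=(\pi^m\alpha!)^{-1/2}z^\alpha e^{-|z|^2/2},\qquad \alpha\in\{0,1,2,\dots\}^m.
\]

\begin{definition}
The \emph{Ginibre process} of $\C^m$ is the determinantal process whose kernel $K$ is the projection on $V$.
\end{definition}

It is stationary, with intensity $\pi^{-m}$. The case $m=1$ is the process of the introduction. We need two classical facts about $V$, see \cite[Chapter 1]{Fol} and \cite{APRT}.

The first one concerns the operators
\[
a_j:=\partial_{\bar z_j}+\frac{z_j}2,\qquad a_j^*=-\partial_{z_j}+\frac{\bar z_j}2,\qquad H:=\sum_{j=1}^ma_j^*a_j .
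\]
They satisfy $[a_j,a_k]=0$ and $[a_j,a_k^*]=\1_{j=k}$, and $a_j$ vanishes on $V$. The functions $(\beta!)^{-1/2}(a^*)^\beta\varphi_\alpha$ are Schwartz functions and form an orthonormal basis of $L^2(\C^m)$. They are eigenfunctions of $H$, with eigenvalue $\beta_1+\dots+\beta_m$.

The second one concerns the \emph{magnetic translations}
\[
(U_wg)(z):=e^{i\,\mathrm{Im}(z\cdot\bar w)}g(z-w),\qquad w\in\C^m.
\]
These unitary operators commute with $K$, $a_j$ and $a_j^*$. For $g,h\in L^2(\C^m)$,
\[
\int|\langle U_wg,h\rangle|^2dw\le\pi^m\|g\|^2\|h\|^2 .
\]
Indeed for $g,h\in V$ there is equality, by Moyal's identity. The general case follows by decomposing $g$ and $h$ along the spaces $(a^*)^\beta V$ and using the triangle and Cauchy-Schwarz inequalities. By diagonalisation, every non-negative trace class operator $S$ therefore satisfies
\begin{equation}\label{eq_average}
\int U_wSU_w^*\,dw\le\pi^m\tr S .
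\end{equation}

If $A$ is bounded, $K\1_AK$ is compact, and by analyticity no non-zero element of $V$ is supported in $A$. Hence
\begin{equation}\label{eq_hole}
\|K\1_AK\|<1\qquad\text{and}\qquad\P(X_A=\emptyset)>0 .
\end{equation}

Finally we enumerate the $\varphi_\alpha$, we call $K_N$ the projection on the span of the first $N$ of them, and we call $X^N$ the associated process. For bounded $A$, the operator $\1_AK_N$ converges to $\1_AK$ in Hilbert-Schmidt norm. Since $K_N\le K$ and $\E[\#X^N_A]\to\E[\#X_A]$, Proposition \ref{propo_lyons} shows that $X^N_A$ converges to $X_A$ in total variation.

\subsection{Percolation}
For $r>0$ we write $B_1\leftrightarrow\partial B_n$ if a connected component of $B_r(\omega)$ meets both $B_1$ and $\partial B_n$. For the Ginibre process and integers $n\ge3$ we set
\[
\theta_n(r):=\P(B_1\leftrightarrow\partial B_n),\qquad\theta(r):=\lim_{n\to\infty}\theta_n(r),\qquad r_c:=\inf\{r>0,\ \theta(r)>0\}.
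\]
Thus $\theta(r)$ is the probability that $B_1$ meets an unbounded component of $B_r(X)$.

\section{Results}\label{section_results}

\subsection{Already known results}
The threshold satisfies $0<r_c<\infty$. This is proved in \cite{GKP} for $m=1$, together with the uniqueness of the unbounded cluster, and in \cite{BY} for stationary determinantal processes. Exponential decay for small $r$ follows from path counting. To our knowledge, it was not known up to $r_c$.

Decision tree inequalities are available for product measures \cite{OSSS,SS}, for monotonic measures \cite{DRT}, for Poisson processes \cite{LPY} and for the Widom-Rowlinson model \cite{DH}. Recent applications of the method include models with short-range dependencies \cite{HM} and real-valued spin models \cite{PV}. Among negatively dependent measures, the closest result we know is due to van den Berg and Don \cite{BD}. It is an OSSS-type inequality for the uniform measure on subsets of a given size.

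\subsection{Sharp phase transition for the Ginibre process}

\begin{theorem}\label{theo_ginibre}
Consider the Ginibre process of $\C^m$, with $m\ge1$.
\begin{enumerate}
\item For every $0<r<r_c$ there exists $\alpha_1>0$ such that, for all $n\ge3$,
\[
\theta_n(r)\le\exp(-\alpha_1n).
\]
\item There exists $\alpha_2>0$ such that, for all $r_c<r\le r_c+1$,
\[
\theta(r)\ge\alpha_2(r-r_c)^2 .
\]
\end{enumerate}
\end{theorem}

In particular $r_c$ is also the threshold for exponential decay, for the finiteness of the mean diameter of a cluster, and for the vanishing of the probability of crossing $B_{2n}\setminus B_n$.

\begin{remark}
The lower bound in the second item is quadratic, whereas the OSSS inequality gives a linear bound for the model of \cite{DH}. We do not expect the exponent $2$ to be optimal. We prove nothing about the vacant set, nor about the zeros of the Gaussian entire function, which are the other model of \cite{GKP} and are not determinantal.
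\end{remark}

\subsection{Sharp phase transition on the lattice}
Let $d\ge2$ and let $\kappa:[0,1]^d\to[0,1]$ be measurable. Following Lyons and Steif \cite{LS}, consider on $\Z^d$ the kernel
\[
K(x,y):=\int_{[0,1]^d}\kappa(t)e^{2i\pi t\cdot(x-y)}dt .
\]
For $p\in[0,1]$, declare open the points of the determinantal process with kernel $pK$. Let $\Lambda_n:=\{-n,\dots,n\}^d$ and $\partial\Lambda_n:=\Lambda_n\setminus\Lambda_{n-1}$. In this setting $\theta_n(p)$ is the probability that an open nearest-neighbour path joins $0$ to $\partial\Lambda_n$. We set $\theta(p):=\lim_n\theta_n(p)$ and $p_c:=\sup\{p\in[0,1],\ \theta(p)=0\}$. Since $pK\le p$, comparison with Bernoulli percolation gives $p_c>0$.

\begin{theorem}\label{theo_lattice}
Assume that $\kappa\ge\varepsilon$ for some $\varepsilon>0$.
\begin{enumerate}
\item For every $p<p_c$ there exists $\alpha_1>0$ such that $\theta_n(p)\le\exp(-\alpha_1n)$ for all $n\ge3$.
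\item If $p_c<1$, there exists $\alpha_2>0$ such that $\theta(p)\ge\alpha_2(p-p_c)^2$ for all $p\in(p_c,1]$.
\end{enumerate}
\end{theorem}

No regularity of $\kappa$ is assumed, so that $K(0,\cdot)$ is in general only square summable.

\section{A decision tree inequality for determinantal processes}\label{section_inequality}

\subsection{Introduction of the formalism}
In this section $K$ is the projection on a space $V$ of finite dimension $N$, and $X$ is the associated process. We fix everywhere defined versions of an orthonormal basis $\varphi_1,\dots,\varphi_N$. The elements of $V$ are then genuine functions, and $v(x)=\langle v,K(\cdot,x)\rangle$.

Fix finitely many disjoint measurable subsets of $E$, called \emph{cells}. A \emph{decision tree} looks at the configuration in one cell after another. The choice of the next cell and the decision to stop depend measurably on what has been seen, and on a random \emph{seed} independent of $X$. We call $A(\omega)$ the union of the visited cells. For a fixed seed,
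\begin{equation}\label{eq_stopping}
\omega'_{A(\omega)}=\omega_{A(\omega)}\quad\Longrightarrow\quad A(\omega')=A(\omega).
\end{equation}
The tree \emph{determines} a function $f$ if the left-hand side of \eqref{eq_stopping} also implies $f(\omega')=f(\omega)$.

The information collected by the tree is measured with two families of projections. For a finite set $\xi\subseteq E$, let $P_\xi$ be the projection on the span of $\{K(\cdot,x),\ x\in\xi\}$. For a measurable set $A$, let
\[
W_A:=\{w\in V^\perp,\ w=0\text{ almost everywhere on }A\},
\]
and let $Q_A$ be the projection on the orthogonal complement of $W_A$ in $V^\perp$. Both $P_\xi$ and $Q_A$ increase with their index.

\begin{definition}
With $A=A(X)$, the \emph{revealment} of the tree is
\[
\delta:=\big\|\E[P_{X_A}]\big\|+\big\|\E[Q_A]\big\|,
\]
where the expectations include the seed. The \emph{energy} of a bounded function $f$ is
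\begin{equation}\label{eq_energy}
\Energy(f):=\frac1{(N-1)!}\int_{E^{N-1}}\big\|(1-K)(D_yf\cdot\psi_y)\big\|^2dy,
\end{equation}
where $\psi_y(x):=\Psi(x,y)$ and $D_yf(x):=f(y\cup\{x\})-f(y)$.
\end{definition}

Dropping the projection $1-K$ in \eqref{eq_energy} bounds the energy by the total influence:
\begin{equation}\label{eq_influence}
\Energy(f)\le\E\Big[\sum_{x\in X}\big(f(X)-f(X\setminus\{x\})\big)^2\Big].
\end{equation}

\begin{theorem}\label{theo_inequality}
If a bounded real function $f$ is determined by a decision tree of revealment $\delta$, then
\[
\Var(f(X))^3\le8\,\delta\,\E[f(X)^2]\,\Energy(f)^2 .
\]
In particular, if $f$ is the indicator of an event of probability $\theta$,
\begin{equation}\label{eq_event}
\theta(1-\theta)^{3/2}\le\sqrt{8\delta}\;\Energy(f).
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{theo_inequality}}
We equip the antisymmetric functions on $E^n$ with the norm $\|G\|^2:=\frac1{n!}\int|G|^2$, and we write $u_1\wedge\dots\wedge u_n$ for the function $\det[u_i(x_j)]$. The wedge products of $n$ distinct elements of an orthonormal basis of $L^2(E)$, taken in increasing order, form an orthonormal basis of this space. For a bounded operator $S$ on $L^2(E)$ we set $\widehat S:=\sum_iS_i$, where $S_i$ acts on the $i$-th variable. If $S$ is a projection, $\widehat S$ counts the factors which lie in its range.

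For $0\le k\le N$, let $\mathcal F_k$ be the eigenspace of $\widehat{1-K}$ with eigenvalue $k$, among antisymmetric functions of $N$ variables. It is spanned by the products of $N-k$ elements of $V$ and $k$ elements of $V^\perp$. In particular $\mathcal F_0=\C\Psi$. We view $f$ as a symmetric function on $E^N$ and we call $F_k$ the projection of $f\Psi$ on $\mathcal F_k$. Then $F_0=\E[f(X)]\Psi$ and $\|f\Psi\|^2=\E[f(X)^2]$. Moreover $\psi_y\in V$, so that $\Energy(f)=\langle\widehat{(1-K)}f\Psi,f\Psi\rangle$. Therefore
\begin{equation}\label{eq_parseval}
\Var(f(X))=\sum_{k\ge1}\|F_k\|^2,\qquad\Energy(f)=\sum_{k\ge1}k\|F_k\|^2 .
\end{equation}

\begin{proposition}\label{propo_level}
Under the assumptions of Theorem \ref{theo_inequality}, for every $k\ge1$,
\[
\|F_k\|^2\le k\,\delta\,\E[f(X)^2].
\]
\end{proposition}

The theorem follows from this proposition. Indeed we may assume that the variance is positive, and then $\delta>0$. Splitting the first sum in \eqref{eq_parseval} at a level $t>0$ gives
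\[
\Var(f(X))\le t^2\delta\,\E[f(X)^2]+\Energy(f)/t,
\]
and we choose $t^2=\Var(f(X))/(2\delta\,\E[f(X)^2])$.

To prove the proposition we first fix the seed. A \emph{leaf} is a pair $\eta=(A,\xi)$, where $A$ is a union of cells and $\xi=(x_1,\dots,x_j)\in A^j$, with $0\le j\le N$, satisfies $A(\xi)=A$. We put on the leaves the measure $d\eta:=\sum_A\sum_j\frac1{j!}d\xi$. For an antisymmetric function $G$ of $N$ variables, its \emph{section} at $\eta$ is the antisymmetric function of $N-j$ variables
\[
G_\eta(y):=G(\xi,y)\,\1_{y\in(A^c)^{N-j}} .
\]
By \eqref{eq_stopping}, each configuration $\omega$ has exactly one $A$ such that $A(\omega_A)=A$, namely $A(\omega)$. Hence
\begin{equation}\label{eq_leaves}
\langle G,G'\rangle=\int\langle G_\eta,G'_\eta\rangle\,d\eta ,
\end{equation}
and the leaf reached by $X$, with its points in a uniform order, has law $\|\Psi_\eta\|^2d\eta$.

Now let $k\ge1$ and let $G\in\mathcal F_k$ have norm one. Its one-particle density matrix is the operator $\gamma$ defined by $\tr(S\gamma)=\langle\widehat SG,G\rangle$. It satisfies $0\le\gamma\le1$, because $\widehat S$ is a projection when $S$ is a projection of rank one. The operators
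\[
\gamma^-:=K(1-\gamma)K\qquad\text{and}\qquad\gamma^+:=(1-K)\gamma(1-K)
\]
are thus non-negative. Both have trace $k$, since $\tr(K\gamma)=N-k$ and $\tr((1-K)\gamma)=k$.

\begin{lemma}\label{lemme_leaf}
For almost every leaf $\eta=(A,\xi)$ such that $\Psi_\eta\ne0$,
\[
\frac{\|G_\eta\|^2}{\|\Psi_\eta\|^2}\ge\frac{|\langle G_\eta,\Psi_\eta\rangle|^2}{\|\Psi_\eta\|^4}+1-\tr(P_\xi\gamma^-)-\tr(Q_A\gamma^+).
\]
\end{lemma}

\begin{proof}
Fix $A$ and let $R$ be the projection on $W_A$. Let $G'$ be the component of $G$ in the eigenspace of $\widehat R$ with eigenvalue $k$. Since $R=\1_{A^c}R\1_{A^c}$, we have $(\widehat RF)_\eta=\widehat RF_\eta$ for any $F$ and almost every $\xi\in A^j$. So $G'_\eta$ is the component of $G_\eta$ with eigenvalue $k$, whereas $\Psi_\eta$ has eigenvalue $0$. As $k\ge1$, Bessel's inequality gives
\begin{equation}\label{eq_bessel}
\|G_\eta\|^2\ge\frac{|\langle G_\eta,\Psi_\eta\rangle|^2}{\|\Psi_\eta\|^2}+\|G'_\eta\|^2 .
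\end{equation}

We compute $\|G'_\eta\|$ in adapted bases. Since $\Psi_\eta\neq0$, the range of $P_\xi$ has dimension $j$. Let $v_1,\dots,v_j$ be an orthonormal basis of it. Its orthogonal complement in $V$ consists of the functions which vanish on $\xi$. In this complement we choose an orthonormal basis $v_{j+1},\dots,v_N$ which diagonalises the form $\|\1_{A^c}v\|^2$. The functions $\1_{A^c}v_i$, $i>j$, are then orthogonal, with squared norms $t_i\in[0,1]$. With $\Delta:=\det[v_a(x_b)]_{1\le a,b\le j}$ we get
\[
\|\Psi_\eta\|^2=|\Delta|^2\prod_{i>j}t_i .
\]
Choose also an orthonormal basis $(w_b)$ of $V^\perp$, depending only on $A$, made of a basis of $W_A$ and a basis of the range of $Q_A$. For the elements of $W_A$ we take versions which vanish everywhere on $A$. We expand
\[
G=\sum_{I,J}c_{I,J}\,e_{I,J},\qquad e_{I,J}:=\bigwedge_{i\notin I}v_i\wedge\bigwedge_{b\in J}w_b,
\]
where $I\subseteq\{1,\dots,N\}$ and $\#I=\#J=k$. Then $G'$ is the sum restricted to the sets $J$ such that $w_b\in W_A$ for all $b\in J$. For each $J$, the sum over $I$ is an everywhere defined function which does not depend on the basis $(v_i)$. For almost every $\xi$, the section of $G'$ can therefore be computed term by term.

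Among the factors of a term of $G'$, only $v_1,\dots,v_j$ can be non-zero on $\xi$. Its section is thus zero if $I$ meets $\{1,\dots,j\}$. Otherwise we say that $(I,J)$ is \emph{good}, and
\[
(e_{I,J})_\eta=\Delta\bigwedge_{i>j,\ i\notin I}\1_{A^c}v_i\wedge\bigwedge_{b\in J}w_b .
\]
These sections are pairwise orthogonal, because $W_A$ is orthogonal to $\1_{A^c}V$. Their squared norms are $|\Delta|^2\prod_{i>j,\,i\notin I}t_i\ge\|\Psi_\eta\|^2$. Hence
\begin{equation}\label{eq_good}
\|G'_\eta\|^2\ge\|\Psi_\eta\|^2\sum_{(I,J)\text{ good}}|c_{I,J}|^2 .
\end{equation}
Finally, each $e_{I,J}$ in the expansion of $G$ is an eigenvector of $j-\widehat{P_\xi}+\widehat{Q_A}$, with eigenvalue
\[
\#(I\cap\{1,\dots,j\})+\#\{b\in J,\ w_b\notin W_A\}.
\]
This integer vanishes only for good pairs. So the total weight of the other pairs is at most
\[
\big\langle(j-\widehat{P_\xi}+\widehat{Q_A})G,G\big\rangle=\tr(P_\xi\gamma^-)+\tr(Q_A\gamma^+).
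\]
Together with \eqref{eq_bessel} and \eqref{eq_good}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propo_level}]
Let $Y:=\langle G_\eta,\Psi_\eta\rangle/\|\Psi_\eta\|^2$, evaluated at the leaf reached by $X$, and let $\E'$ be the expectation given the seed. We integrate Lemma \ref{lemme_leaf} against $\|\Psi_\eta\|^2d\eta$. By \eqref{eq_leaves} the left-hand side has integral at most $\|G\|^2=1$, so
\[
\E'[|Y|^2]\le\E'\big[\tr(P_{X_A}\gamma^-)+\tr(Q_A\gamma^+)\big].
\]
Since $f$ is a function of the leaf, \eqref{eq_leaves} also gives $\langle G,f\Psi\rangle=\E'[f(X)Y]$. We apply the Cauchy-Schwarz inequality and then average over the seed. As $\gamma^\pm$ are deterministic and non-negative with trace $k$,
\[
|\langle G,f\Psi\rangle|^2\le\E[f(X)^2]\Big(\tr\big(\E[P_{X_A}]\gamma^-\big)+\tr\big(\E[Q_A]\gamma^+\big)\Big)\le k\,\delta\,\E[f(X)^2].
\]
The supremum of the left-hand side over unit vectors $G\in\mathcal F_k$ is $\|F_k\|^2$.
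\end{proof}

\section{Proof of Theorem \ref{theo_ginibre}}\label{section_ginibre}

We return to the notation of Section \ref{section_def_ginibre}. We fix $0<r_-<r_+<\infty$ and consider radii in $[r_-,r_+]$. The positive constants $c$ and $C$ depend only on $m$, $r_-$ and $r_+$, and may change from line to line. For a given $n\ge3$, let $f_r$ be the indicator of $B_1\leftrightarrow\partial B_n$. We apply Theorem \ref{theo_inequality} to $X^N$, and we write $\delta_N$ and $\Energy_N$ for the corresponding revealment and energy. They are controlled by the next two propositions.

\begin{proposition}\label{propo_revealment}
There is a decision tree, not depending on $N$, which determines $f_r$ and satisfies for all $\ell\ge3$
\[
\limsup_{N\to\infty}\delta_N\le C\Big(\frac\ell n+\theta_\ell(r)\Big).
\]
\end{proposition}

\begin{proposition}\label{propo_energy}
For $r_-\le a<b\le r_+$,
\[
\limsup_{N\to\infty}\int_a^b\Energy_N(f_r)\,dr\le C\big(\theta_n(b)-\theta_n(a)\big).
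\]
\end{proposition}

Let us first deduce the theorem. We have $\E[f_r(X^N)]\to\theta_n(r)$, and $1-\theta_n(r)\ge\P(X_{B_{1+r_+}}=\emptyset)>0$ by \eqref{eq_hole}. Inequality \eqref{eq_event}, the two propositions and Fatou's lemma thus give, for all $\ell,n\ge3$,
\begin{equation}\label{eq_differential}
\theta_n(b)-\theta_n(a)\ge c\int_a^b\frac{\theta_n(t)}{\sqrt{\ell/n+\theta_\ell(t)}}\,dt .
\end{equation}
We combine this with two lemmas of a standard kind, which are proved in the Annex.

\begin{lemma}\label{lemme_integration}
Let $(\theta_n)_{n\ge3}$ be a non-increasing sequence of non-decreasing functions from an interval to $[0,1]$, with limit $\theta$. Assume \eqref{eq_differential} for all $\ell,n\ge3$ and all $a<b$ in this interval. Then, for such $a$ and $b$:
\begin{enumerate}
\item if $\theta(b)=0$, then $\liminf_{\ell\to\infty}\ell^d\theta_\ell(a)=0$;
\item if $\theta(a)>0$, then $\theta(b)\ge c^2(b-a)^2/4$.
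\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemme_finite_size}
In the setting of Theorem \ref{theo_ginibre} or of Theorem \ref{theo_lattice}, fix the parameter and assume that $\theta_3<1$ and $\liminf_\ell\ell^d\theta_\ell=0$. Then $\theta_n\le e^{-\alpha n}$ for some $\alpha>0$ and all $n\ge3$.
\end{lemma}

For $r<r_c$, we take $[r_-,r_+]=[r,r_c]$, $a=r$ and $b\in(r,r_c)$. The two lemmas give the first item of Theorem \ref{theo_ginibre}. For the second item we take $[r_-,r_+]=[r_c,r_c+1]$ and $b=r$, and we let $a$ decrease to $r_c$. It remains to prove the two propositions.

\subsection{Proof of Proposition \ref{propo_revealment}}
The definitions of $P_\xi$ and $Q_A$ also make sense for the infinite-dimensional space $V$. We keep these symbols for $V$, and we write $P^N_\xi$ and $Q^N_A$ for the range of $K_N$. The following lemma reduces the revealment to two densities.

\begin{lemma}\label{lemme_stationary}
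Consider a decision tree whose cells are contained in a ball $B_s$. Assume that $A(X)\subseteq\Stat$, where $\Stat$ is a random closed set such that $(X,\Stat)$ is stationary. Let
\[
u:=\E\big[\#(X\cap\Stat\cap[0,1)^d)\big],\qquad v:=\P(0\in\Stat).
\]
Then $\limsup_N\delta_N\le\pi^mu+3v$.
\end{lemma}

\begin{proof}
We begin with a formula for $Q_A$. Let $A$ be bounded and let $T:=K\1_AK$, which has norm less than one by \eqref{eq_hole}. The space $\1_{A^c}V$ is then closed, and its projection is $\1_{A^c}K(1-T)^{-1}K\1_{A^c}$. The space $W_A$ is its orthogonal complement in $L^2(A^c)$. For $w\in V^\perp$ we have $K\1_{A^c}w=-K\1_Aw$. It follows that
\begin{equation}\label{eq_Q}
Q_A=(1-K)\1_A(1-K)+S_A,\qquad S_A:=D(1-T)^{-1}D^*,\qquad D:=(1-K)\1_AK .
\end{equation}
Since $D^*D=T-T^2$, the non-negative operator $S_A$ has trace $\tr T=\pi^{-m}|A|$. The magnetic translations commute with $K$, and hence
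\[
P_{\xi+w}=U_wP_\xi U_w^*,\qquad S_{A+w}=U_wS_AU_w^* .
\]

Now let $A=A(X)$ and $R>s$. For $w\in B_{R-s}$ we have $A\subseteq\Stat\cap B_R(w)$. By monotonicity of the projections, stationarity and \eqref{eq_Q},
\[
\E[P_{X_A}]\le U_w\,\E[P_{X\cap\Stat\cap B_R}]\,U_w^*,\qquad
\E[Q_A]\le v+U_w\,\E[S_{\Stat\cap B_R}]\,U_w^* .
\]
The two expectations on the right have traces at most $u|B_R|$ and $\pi^{-m}v|B_R|$. We average over $w\in B_{R-s}$, use \eqref{eq_average} and let $R\to\infty$. This gives
\begin{equation}\label{eq_infinite}
\|\E[P_{X_A}]\|\le\pi^mu,\qquad\|\E[S_A]\|\le\|\E[Q_A]\|\le2v .
\end{equation}

We finally pass to finite $N$. For distinct points $x$ the functions $K(\cdot,x)$ are linearly independent, and $K_N(\cdot,x)\to K(\cdot,x)$ in $L^2$. So $P^N_\xi\to P_\xi$ in norm for each finite $\xi$. Formula \eqref{eq_Q} holds for $K_N$ and defines operators $S^N_A\le Q^N_A\le1$. For each bounded $A$ we have $S^N_A\to S_A$ in norm, because $\1_AK_N\to\1_AK$ in Hilbert-Schmidt norm and $K_N\to K$ strongly. The tree only looks at $B_s$, where $X^N$ converges to $X$ in total variation. By dominated convergence, with $A=A(X)$,
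\[
\limsup_{N\to\infty}\delta_N\le\|\E[P_{X_A}]\|+\sup_z\P(z\in A)+\|\E[S_A]\|.
\]
The middle term is at most $v$, and \eqref{eq_infinite} concludes the proof.
\end{proof}

We now define the tree. It is a stationary version of the usual exploration of \cite{DRT,DH}. Let $L:=n/(2\sqrt d)$. The seed is a uniform point $\zeta\in[0,L)^d$, and the \emph{grid} is the set
\[
\Gamma:=\{x\in\R^d,\ x_i\in\zeta_i+L\Z\text{ for some }i\}.
\]
The cells are the cubes $z+[0,1)^d$, $z\in\Z^d$, at distance at most $r$ from $B_n$. At each step, let $\xi$ be the set of points found so far, and let $F$ be the union of $\Gamma$ and of the components of $B_r(\xi)$ which meet $\Gamma$. The tree visits the first unvisited cell, in lexicographic order, at distance at most $r$ from $F$. It stops when there is none.

A path in $B_n$ from $B_1$ to $\partial B_n$ has diameter at least $n-1>L\sqrt d$, so it meets $\Gamma$. If this path lies in $B_r(\omega)$, all the balls which meet it are found. Hence the tree determines $f_r$.

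Let $\Stat$ be the set of points at distance at most $r+\sqrt d$ from the union of $\Gamma$ and of the components of $B_r(X)$ which meet $\Gamma$. Then $A(X)\subseteq\Stat$ and $(X,\Stat)$ is stationary. Set $R:=r_++2\sqrt d$. If $\Stat$ meets $[0,1)^d$, then one of the following events occurs:
\begin{itemize}
\item $\mathcal D_1$: the grid meets $B_{R+\ell}$;
\item $\mathcal D_2$: a path in $B_r(X)$ joins $\partial B_R$ to $\partial B_{R+\ell}$ inside the closed annulus between them.
\end{itemize}
The event $\mathcal D_1$ is independent of $X$ and has probability at most $2d(R+\ell)/L\le C\ell/n$. Covering $\partial B_R$ with unit balls centred on it gives $\P(\mathcal D_2)\le C\theta_\ell(r)$. Moreover $\mathcal D_2$ is increasing and depends only on the points outside $[0,1)^d$. By negative association (Proposition \ref{propo_lyons}),
\[
v\le\P(\mathcal D_1)+\P(\mathcal D_2),\qquad u\le\pi^{-m}\big(\P(\mathcal D_1)+\P(\mathcal D_2)\big).
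\]
Proposition \ref{propo_revealment} now follows from Lemma \ref{lemme_stationary}. \qed

\subsection{Proof of Proposition \ref{propo_energy}}
The bound \eqref{eq_influence} would lead to the effect of deleting points. To obtain the effect of the radius, we keep the projection $1-K$ and reduce the energy to a boundary integral. We denote by $\Haus$ the Hausdorff measure of dimension $d-1$. The following trace inequality is proved in the Annex.

\begin{lemma}\label{lemme_trace}
Let $F\subset\R^d$ be compact and non-empty, and let $\Sigma:=\{x,\ \dist(x,F)=r\}$ with $r\ge r_-$. For every non-negative function $G$ of class $C^1$,
\[
\int_\Sigma G\,d\Haus\le C\int_{\R^d}(G+|\nabla G|)\,dx .
\]
In particular $\Haus(\Sigma)<\infty$.
\end{lemma}

\begin{lemma}\label{lemme_boundary}
Let $F_1,F_2$ be compact and non-empty, and let $\Omega:=\{x,\ \dist(x,F_1)\le r,\ \dist(x,F_2)\le r\}$ with $r\ge r_-$. For every $\psi\in V$,
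\[
\|(1-K)(\1_\Omega\psi)\|^2\le C\int_{\partial\Omega}|\psi|^2\,d\Haus .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a finite combination of the basis eigenfunctions of $H$ with positive eigenvalues. Such functions are dense in $V^\perp$. Write $\phi=Hh$ with $h$ of the same form, and set $g_j:=a_jh$, so that $\phi=\sum_ja_j^*g_j$. Since $a_j\psi=0$, we have $\psi\,\overline{a_j^*g_j}=-\partial_{\bar z_j}(\psi\,\overline{g_j})$.

The boundary of $\Omega$ is contained in the union of two sets $\Sigma$ as in Lemma \ref{lemme_trace}, so its measure is finite. The compact set $\Omega$ has therefore finite perimeter, and the Gauss-Green formula applies \cite[Chapter 3]{AFP}. With $G:=\sum_j|g_j|^2$, it gives
\begin{equation}\label{eq_green}
|\langle\1_\Omega\psi,\phi\rangle|\le\sum_j\int_{\partial\Omega}|\psi||g_j|\,d\Haus
\le C\Big(\int_{\partial\Omega}|\psi|^2d\Haus\Big)^{1/2}\Big(\int_{\R^d}(G+|\nabla G|)\,dx\Big)^{1/2}.
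\end{equation}
For any Schwartz function $g$,
\[
\partial_{\bar z_k}|g|^2=\bar g\,a_kg-g\,\overline{a_k^*g},\qquad\|a_k^*g\|^2=\|a_kg\|^2+\|g\|^2 .
\]
Using these identities and then the commutation relations, we obtain
\[
\int(G+|\nabla G|)\,dx\le C\Big(\sum_j\|a_jh\|^2+\sum_{j,k}\|a_ka_jh\|^2\Big)
=C\big\langle(H+H(H-1))h,h\big\rangle=C\|\phi\|^2 .
\]
The lemma follows by taking the supremum in \eqref{eq_green} over $\|\phi\|=1$.
\end{proof}

For $x_1,\dots,x_N\in\R^d$, consider the threshold radius
\[
\rho(x_1,\dots,x_N):=\inf\{r>0,\ f_r(\{x_1,\dots,x_N\})=1\},
\]
which plays the role of the threshold level used for Gaussian fields in \cite{MRV}. The balls being closed, $f_r=\1_{\rho\le r}$. If each point moves by at most $t$, then $\rho$ changes by at most $t$. By Rademacher's theorem,
\begin{equation}\label{eq_lipschitz}
\sum_{i=1}^N|\nabla_{x_i}\rho|\le1\quad\text{almost everywhere.}
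\end{equation}

Fix $y\in(\R^d)^{N-1}$. If $f_r(y)=1$, then $D_yf_r=0$. Otherwise, let $F_1$ be the union of $B_1$ and of the components of $B_r(y)$ which meet it, and define $F_2$ in the same way from $\partial B_n$. A new ball creates the connection if and only if it meets both $F_1$ and $F_2$. So $D_yf_r=\1_\Omega$, where $\Omega$ is the set of Lemma \ref{lemme_boundary}. We have $\Omega\subseteq B_{n+r_+}$. Also $\Omega=\{x,\ \rho(x,y)\le r\}$, so that $\rho(\cdot,y)=r$ on $\partial\Omega$.

Let $\varepsilon_N:=\|(K-K_N)\1_{B_{n+r_+}}\|^2$, which tends to zero. The projection $1-K_N$ is the sum of the projections $1-K$ and $K-K_N$. In both cases above, Lemma \ref{lemme_boundary} therefore yields
\[
\|(1-K_N)(D_yf_r\cdot\psi_y)\|^2\le C\int_{\{\rho(\cdot,y)=r\}}|\psi_y|^2d\Haus+\varepsilon_N\int_{B_{n+r_+}}|\psi_y|^2dx .
\]
We integrate over $r\in(a,b]$ with the coarea formula, and then over $y$. By symmetry of $\rho$ and of $|\Psi|$,
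\[
\int_a^b\Energy_N(f_r)\,dr\le C\,\E\Big[\1_{a<\rho(X^N)\le b}\sum_{i=1}^N|\nabla_{x_i}\rho(X^N)|\Big]+(b-a)\,\varepsilon_N\,\pi^{-m}|B_{n+r_+}| .
\]
By \eqref{eq_lipschitz} the expectation is at most $\E[f_b(X^N)]-\E[f_a(X^N)]$, which converges to $\theta_n(b)-\theta_n(a)$. This proves Proposition \ref{propo_energy}. \qed

\section{Proof of Theorem \ref{theo_lattice}}\label{section_lattice}

Fix $0<p_-<p_+<1$ and $p\in[p_-,p_+]$. Let $M$ be the restriction of the matrix $pK$ to $\Lambda_n$, so that $p\varepsilon\le M\le p$. We use the standard dilation of $M$ to a projection \cite{Lyo}. Let $E$ be the disjoint union of $\Lambda_n$ and of a copy of it, and let
\[
\widetilde K:=\begin{pmatrix}M&\sqrt{M(1-M)}\\ \sqrt{M(1-M)}&1-M\end{pmatrix}.
\]
This is a projection of $L^2(E)$. If $X$ is the associated process, $X_{\Lambda_n}$ is distributed as the set of open sites of $\Lambda_n$. The cells are the sites of $\Lambda_n$, and $f$ is the indicator of the connection from $0$ to $\partial\Lambda_n$.

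Let $A\subseteq\Lambda_n$. The range of $P_{X_A}$ is contained in $\widetilde KL^2(A)$, and the range of $Q_A$ is $(1-\widetilde K)L^2(A)$. The Gram matrices of the columns which span these two spaces are the restrictions to $A$ of $M$ and $1-M$. They are at least $p\varepsilon$ and $1-p$. Hence
\[
P_{X_A}\le\frac1{p\varepsilon}\widetilde K\1_A\widetilde K,\qquad Q_A\le\frac1{1-p}(1-\widetilde K)\1_A(1-\widetilde K),
\]
and every decision tree satisfies
\[
\delta\le\Big(\frac1{p\varepsilon}+\frac1{1-p}\Big)\max_{x\in\Lambda_n}\P(x\in A(X)).
\]

We use the tree of \cite{DRT}. It picks $s$ uniformly in $\{1,\dots,n\}$, visits $\partial\Lambda_s$, and explores the open clusters of these sites inside $\Lambda_n$. It determines $f$. If $x$ is visited, then either $|s-\|x\|_\infty|\le\ell+1$, or a neighbour of $x$ is connected to distance $\ell$. Therefore
\[
\P(x\in A(X))\le\frac{2\ell+3}n+2d\,\theta_\ell(p).
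\]

The open sites form an independent thinning of the process with kernel $K$. Applying Russo's formula conditionally on that process, we see that the right-hand side of \eqref{eq_influence} equals $p\,\theta_n'(p)$. Moreover $1-\theta_n(p)\ge1-p$. So \eqref{eq_event} gives \eqref{eq_differential} on $[p_-,p_+]$, with $c$ depending on $d,\varepsilon,p_-,p_+$. Lemmas \ref{lemme_integration} and \ref{lemme_finite_size} then give the first item. They also give the second item on $(p_c,(1+p_c)/2]$, and it extends to $(p_c,1]$ by monotonicity. \qed

\section{Annex}\label{section_annex}

\subsection{Proof of Lemma \ref{lemme_integration}}
For $t<t'$ in the interval, set $\lambda:=c/\sqrt{\ell/n+\theta_\ell(t')}$. By \eqref{eq_differential} and monotonicity, $\theta_n(s')\ge(1+\lambda(s'-s))\theta_n(s)$ whenever $t\le s<s'\le t'$. Subdividing $[t,t']$ gives
\begin{equation}\label{eq_gronwall}
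\theta_n(t)\le\exp\Big(-\frac{c\,(t'-t)}{\sqrt{\ell/n+\theta_\ell(t')}}\Big).
\end{equation}
Assume that $\theta(b)=0$. Let $M_{j+1}:=M_j^{2d+1}$, where the integer $M_0\ge2$ is so large that
\[
\sum_{j\ge0}M_j^{-1/4}\le b-a\qquad\text{and}\qquad\exp\big(-cM_j^{1/4}/\sqrt2\big)\le\frac1{M_{j+1}}\quad\text{for all }j.
\]
Choose $\ell_0$ such that $\theta_{\ell_0}(b)\le1/M_0$, and set $b_0:=b$, $b_{j+1}:=b_j-M_j^{-1/4}$ and $\ell_{j+1}:=M_j\ell_j$. By \eqref{eq_gronwall} and induction, $\theta_{\ell_j}(b_j)\le1/M_j$ for all $j$. Since $b_j\ge a$ and $\ell_{j+1}\le\ell_0M_j^2$, we obtain $\ell_{j+1}^d\theta_{\ell_{j+1}}(a)\le\ell_0^d/M_j$, which tends to zero.

Assume now that $\theta(a)>0$. In \eqref{eq_differential}, applied on a subinterval $[t,t']$ of $[a,b]$, the integrand is at most $\theta(a)^{-1/2}$. Letting $n\to\infty$ and then $\ell\to\infty$ gives $\theta(t')-\theta(t)\ge c\int_t^{t'}\sqrt\theta$. The non-decreasing function $\sqrt\theta$ has thus a derivative at least $c/2$ almost everywhere on $[a,b]$, and $\sqrt{\theta(b)}\ge c(b-a)/2$. \qed

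\subsection{Proof of Lemma \ref{lemme_finite_size}}
Consider the Ginibre process and let $\ell\ge r+2$. For $x\in\ell\Z^d$, call the cube $x+[-\ell/2,\ell/2]^d$ \emph{bad} if $B_r(X)$ contains a path from a point $y$ of the cube to $\partial B_{\ell+1}(y)$. This event is increasing and depends only on the points in $x+[-5\ell/2,5\ell/2]^d$. Covering the cube with unit balls shows that its probability $q$ is at most $C_d\,\ell^d\theta_\ell$.

If $n\ge2\ell+4$, all the cubes met by a path in $B_r(X)$ from $B_1$ to $\partial B_n$ are bad. Among them there is a sequence of $j:=\lfloor n/(\ell\sqrt d)\rfloor$ distinct cubes, starting at the origin, each touching the previous one. There are at most $3^{dj}$ such sequences. Each of them contains at least $j/11^d$ cubes whose centres are at mutual distance at least $6\ell$ in the supremum norm. By negative association,
\[
\theta_n\le\big(3^dq^{1/11^d}\big)^j .
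\]
By assumption we can choose $\ell$ so that the bracket is at most $1/2$. The finitely many small values of $n$ are covered by $\theta_n\le\theta_3<1$.

On $\Z^d$ the proof is the same. A cube is bad if one of its sites is joined by an open path to a site at distance $\ell$ in the supremum norm. \qed

\subsection{Proof of Lemma \ref{lemme_trace}}
For $x\in\Sigma$ there is a unit vector $\nu$ such that $x+r\nu\in F$. Every $x'\in\Sigma$ satisfies $|x'-x-r\nu|\ge r$, that is
\[
(x'-x)\cdot\nu\le\frac{|x'-x|^2}{2r}.
\]
Fix a finite set of unit vectors $e$ such that each unit vector is within distance $1/4$ of one of them. Let $\Sigma_e$ be the closed set of the points of $\Sigma$ for which $\nu$ can be chosen within distance $1/4$ of $e$. Tile $\R^d$ with cubes $\Delta$ of diameter $r_-/2$. For $x,x'\in\Sigma_e\cap\Delta$, the previous inequality and its symmetric version give $|(x'-x)\cdot e|\le|x'-x|/2$. Hence $\Sigma_e\cap\Delta$ is a graph in the direction $e$, with Lipschitz constant at most $1$. Integrating over this graph the inequality
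\[
G(x)\le\int_0^1(G+|\nabla G|)(x+te)\,dt,
\]
we get
\[
\int_{\Sigma_e\cap\Delta}G\,d\Haus\le C\int_{\Delta+B_1}(G+|\nabla G|)\,dx .
\]
The sets $\Delta+B_1$ have bounded overlap, so it suffices to sum over $\Delta$ and $e$. \qed

\begin{thebibliography}{99}
\bibitem{APRT} L.~D. Abreu, J.~M. Pereira, J.~L. Romero and S.~Torquato. The Weyl-Heisenberg ensemble: hyperuniformity and higher Landau levels. \emph{J. Stat. Mech.}, 043103, 2017.
\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.}, 108, 1987.
\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.
\bibitem{BD} J.~van den Berg and H.~Don. An OSSS-type inequality for uniformly drawn subsets of fixed size. arXiv preprint, 2022.
\bibitem{BY} B.~B\l aszczyszyn and D.~Yogeshwaran. Clustering and percolation of point processes. \emph{Electron. J. Probab.}, 18, 2013.
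\bibitem{DH} D.~Dereudre and P.~Houdebert. Sharp phase transition for the continuum Widom-Rowlinson model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.
\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.}, 189, 2019.
\bibitem{Fol} G.~B. Folland. \emph{Harmonic analysis in phase space}. Princeton University Press, 1989.
\bibitem{Gho} S.~Ghosh. Determinantal processes and completeness of random exponentials: the critical case. \emph{Probab. Theory Related Fields}, 163, 2015.
\bibitem{GKP} S.~Ghosh, M.~Krishnapur and Y.~Peres. Continuum percolation for Gaussian zeroes and Ginibre eigenvalues. \emph{Ann. Probab.}, 44, 2016.
\bibitem{GP} S.~Ghosh and Y.~Peres. Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. \emph{Duke Math. J.}, 166, 2017.
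\bibitem{Gin} J.~Ginibre. Statistical ensembles of complex, quaternion, and real matrices. \emph{J. Math. Phys.}, 6, 1965.
\bibitem{Gol} A.~Goldman. The Palm measure and the Voronoi tessellation for the Ginibre process. \emph{Ann. Appl. Probab.}, 20, 2010.
\bibitem{HM} O.~Henry and P.~M\"orters. Sharp phase transition for percolation with short-range dependencies. arXiv:2607.14993, 2026.
\bibitem{HKPV} J.~B. Hough, M.~Krishnapur, Y.~Peres and B.~Vir\'ag. \emph{Zeros of Gaussian analytic functions and determinantal point processes}. American Mathematical Society, 2009.
\bibitem{LPY} G.~Last, G.~Peccati and D.~Yogeshwaran. Phase transitions and noise sensitivity on the Poisson space via stopping sets and decision trees. \emph{Random Structures Algorithms}, 63, 2023.
\bibitem{Lyo} R.~Lyons. Determinantal probability: basic properties and conjectures. In \emph{Proceedings of the International Congress of Mathematicians, Seoul}, Vol.~IV, 2014.
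\bibitem{LS} R.~Lyons and J.~E. Steif. Stationary determinantal processes: phase multiplicity, Bernoullicity, entropy, and domination. \emph{Duke Math. J.}, 120, 2003.
\bibitem{MR} R.~Meester and R.~Roy. \emph{Continuum percolation}. Cambridge University Press, 1996.
\bibitem{Men} M.~V. Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.}, 33, 1986.
\bibitem{MRV} S.~Muirhead, A.~Rivera and H.~Vanneuville. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.}, 51, 2023.
\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~Servedio. Every decision tree has an influential variable. In \emph{46th IEEE Symposium on Foundations of Computer Science}, 2005.
\bibitem{PV} C.~Panagiotis and W.~Veitch. Subcritical sharpness for real-valued spin models. arXiv:2605.31344, 2026.
\bibitem{SS} O.~Schramm and J.~E. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.}, 171, 2010.
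\end{thebibliography}
\end{document}
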